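\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,cite}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\cal E}}
\newcommand{\HH}{{\cal H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}

\begin{document}

\begin{center}
{\bf\large ON NON-UNIQUENESS OF RECOVERING SCHR\"ODINGER OPERATORS FROM THE SCATTERING OF ONE PLANE WAVE AT ALL ENERGIES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} The scattering amplitude of $-\Delta+q(x)$ in $\R^3,$ given at all energies for two opposite incident directions, is known to determine a smooth compactly supported real potential. Whether one incident direction determines a potential is the long-standing {\it fixed angle problem}. We give a {\it negative} answer for potentials with power decay of any prescribed order. For each $N$ we construct a continuum of real smooth potentials, decaying like $|x|^{-N}$ with all derivatives and having no bound states, whose amplitudes for one incident direction agree at all energies and in all outgoing directions. The construction carries over to scattering theory an idea of Djuri\'c and Buterin for Sturm--Liouville operators with delay. The case of compact support is not decided.

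\bigskip
{\large\bf 1. Introduction}

\medskip
Formally determined inverse scattering problems, in which the data and the unknown depend on the same number of variables, have been studied for decades; see \cite{Pr,BLM,St,Ru,BCL,RS1,RS2,HZZZ}. Write $x=(x',z)\in\R^2\times\R,$ $\la x\ra=(1+|x|^2)^{1/2}$ and $\omega=(0,0,1).$ Let $q$ be real with $|q(x)|\le C\la x\ra^{-N},$ $N>3.$ The scattering solutions of $-\Delta u+qu=k^2u$ are defined by
\begin{equation}\label{LS}
u(x,k,\theta)=e^{ik\theta\cdot x}-G_k(qu),\qquad G_k\sigma(x)=\int\frac{e^{ik|x-y|}}{4\pi|x-y|}\,\sigma(y)\,dy,\qquad \theta\in S^2,
\end{equation}
and the scattering amplitude for the incident direction $\omega$ is
$$
{\cal A}_q(k,\theta)=-\frac1{4\pi}\int e^{-ik\theta\cdot x}q(x)u(x,k,\omega)\,dx.
$$

{\bf Inverse Problem 1.} Given ${\cal A}_q(k,\theta)$ for all $k>0$ and $\theta\in S^2,$ find $q(x).$

\smallskip
The linearization at $q=0$ amounts to inverting the Fourier transform, and Prosser \cite{Pr} gave a series solution for small potentials. Bayliss, Li and Morawetz \cite{BLM} showed that the data identify the zero potential. Stefanov \cite{St} proved uniqueness for small and for generic compactly supported potentials, and Ruiz \cite{Ru} recovered singularities. The strongest global results we know are due to Rakesh and Salo \cite{RS1,RS2}. In $C_c^\infty$ the two directions $\pm\omega$ suffice, and one direction suffices under symmetry or horizontal control assumptions. The recent paper \cite{HZZZ} on recovering the support also uses two directions. Uniqueness for one direction and compact support was claimed in \cite{Ra}, but the proof has a gap, and the question is recorded as open in \cite{BCL,RS1}.

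We know of no earlier counterexample to uniqueness in Inverse Problem~1 in any class of decaying real potentials. Examples such as \cite{GN,LM} concern one energy or a bounded range of energies. On the line, the reflection coefficient determines a rapidly decaying potential unless there are bound states \cite{DT}.

In this paper we prove that Inverse Problem~1 is not uniquely solvable for any $N,$ even among smooth potentials without bound states (Theorem~2). Our examples have only finite, though arbitrary, decay order. We do not decide the Schwartz class or the class $C_c^\infty$ considered in \cite{RS1,RS2}. The theorem shows that a uniqueness proof there must use more than smoothness and decay of finite order.

The key idea comes from Djuri\'c and Buterin \cite{DB1,DB2}. In their problem a fixed part of the potential generates, through the quadratic term of the data, a compact operator acting on another part. They rescale the fixed part until an eigenvalue of this operator cancels the linear term. The eigenfunction, together with a compensating term placed elsewhere, is then invisible. For the Neumann condition it must also have mean zero \cite{DB2}. Our fixed part is a pair of weak mirrors, one parabolic and one flat, and the travel time to the mirrors plays the role of the delay. The mean value condition is replaced by the absence of low angular harmonics. Since the Born series does not terminate, we pass from the eigenfunction to exact equality of data by bifurcation theory \cite{FP}. Theorem~1 reduces the counterexample to an eigenvalue problem, which Proposition~1 solves.

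\bigskip
{\large\bf 2. The main results}

\medskip
Every $\xi$ with $\xi_3\ne0$ can be written uniquely as $\xi=k(\theta-\omega)$ with $k\in\R,$ $\theta\in S^2,$ and
\begin{equation}\label{xi}
k=k(\xi)=-\frac{|\xi|^2}{2\xi_3},\qquad d\xi=\frac12|\xi|^2\,dk\,d\theta.
\end{equation}
Put $\nu(\xi)=|\xi'|/|\xi_3|,$ $\rho(x)=|x|+z,$ $D=-i\nabla$ and $T_\tau=e^{-i\tau k(D)}.$ Let $\E=\dot H^1(\R^3)\subset L^6.$ For $F\in\E,$ the function $F^\sharp(x,t)=(T_{t-z}F)(x)$ is the finite energy solution of the free wave equation with trace $F$ on the plane $t=z.$ Put $JF(x)=F^\sharp(x,-z).$ Let ${\cal N}$ be the class of functions whose Fourier transforms lie in $C_c^\infty(\{0<\nu<\infty\}).$

Fix real functions $b\in C_c^\infty(0.4,0.6),$ $p\in C_c^\infty(-1,1)$ and $h\in{\cal N},$ where $h$ is axisymmetric and $0.7<\nu<0.9$ on ${\rm supp}\,\hat h.$ Consider the operator
\begin{equation}\label{M}
M=AB,\qquad AF(x)=\int_\R h^\sharp(x,t)F^\sharp(x,t)\,dt,\qquad B=-b(\nu(D))\int p'(s)T_{-2s}J\,ds.
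\end{equation}
We shall see that $A,$ and hence $M,$ is compact in $\E.$ Let $\vartheta$ be the polar angle of $x'.$ A subscript $m$ on a function space denotes its subspace of real functions of the form $\sum_{j\ge1}F_j(|x'|,z)\cos jm\vartheta.$ Each $\E_m$ is invariant under $M.$

Throughout, $\chi$ is a smooth radial cutoff equal to $1$ on the unit ball and to $0$ outside the ball of radius $2.$ Take $\chi^0\in C_c^\infty(0.65,0.95)$ equal to $1$ on $[0.7,0.9].$ For small $\delta>0,$ large $R$ and $\alpha\ge0,$ put $g=\alpha/\delta$ and
\begin{equation}\label{mirrors}
\begin{gathered}
\varphi_1=-2g\,\chi^0\Big(\frac{|x'|}R\Big)\chi\Big(\frac{\rho(x)-R}{R^{1/10}}\Big)\,\partial_z\Delta^{-1}T_{-R}h,\qquad
\varphi_2=\delta\, b\Big(\frac{|x'|}R\Big)p\Big(z-\frac R2\Big),\\
\varphi=\varphi_1+\varphi_2,\qquad \psi=e^\varphi,\qquad q_\alpha=\frac{\Delta\psi}\psi\in C_c^\infty(\R^3).
\end{gathered}
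\end{equation}
The two mirrors occupy the set $\Sigma_1,$ which is the support of the cutoffs in $\varphi_1,$ and the set $\Sigma_2=\{0.4R\le|x'|\le0.6R,\ |z-R/2|\le1\}.$

Informally, the paraboloid $\rho=R$ focuses part of the incident pulse at the origin at time $R.$ A perturbation near the origin therefore radiates twice. Its second signal is cancelled by a compensating perturbation on the paraboloid. The latter is also lit by the flat mirror, and the resulting wave is $-\alpha M$ times the first signal, up to transposition.

\smallskip
{\bf Theorem 1. }{\it For each $N>3$ there is $m_0$ with the following property. Suppose that, for some $m\ge m_0,$ the operator $M$ in $\E_m$ has an eigenvalue $\eta>0$ of odd algebraic multiplicity. Then there are $\delta$ and $R$ for which one can find $\alpha$ and a real continuous $W\ne0,$ with zero mean in $\vartheta$ and with $\sup\la x\ra^N|W|$ arbitrarily small, such that all the potentials
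\begin{equation}\label{family}
q_\alpha+W\circ{\cal R},\qquad {\cal R}\ \text{a rotation about the $z$-axis},
\end{equation}
have the same amplitude ${\cal A}(k,\theta)$ for all $k>0$ and $\theta\in S^2.$}

\smallskip
The required eigenvalue is supplied by the next statement.

\smallskip
{\bf Proposition 1. }{\it For each $m_0$ there exist $h,$ $b,$ $p$ as above and $m\ge m_0$ such that $M$ has a positive eigenvalue of odd algebraic multiplicity in $\E_m.$}

\smallskip
Only finitely many rotations preserve $W,$ so (\ref{family}) contains a continuum of different potentials. Hence Inverse Problem~1 is {\it not uniquely solvable}. The final statement adds regularity and positivity.

\smallskip
{\bf Theorem 2. }{\it For each $N>3$ there is a continuum of different real potentials $q\in C^\infty(\R^3)$ with the same amplitude ${\cal A}_q(k,\theta)$ for all $k>0,$ $\theta\in S^2,$ such that
$$
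|\partial^\beta q(x)|\le C_\beta\la x\ra^{-N}\quad\text{for all }\beta,\qquad -\Delta+q\ge c|x|^{-2}\quad\text{for some }c>0.
$$}

All three statements are proved in the next section.

\bigskip
{\large\bf 3. The proofs}

\medskip
Let $\HH=\dot H^{-1}(\R^3).$ It is dual to $\E$ under $\la F,Y\ra=\int FY\,dx,$ and a superscript $t$ denotes the transpose. An exponent $-\infty$ means that an estimate holds with every negative power. We use the trace and resolvent estimates \cite{AH}
\begin{equation}\label{AH}
k^2\int_{S^2}|\hat\sigma(k\theta)|^2d\theta\lesssim\|\la x\ra^{\frac12+\ve}\sigma\|_2^2,\qquad
\|1_O\nabla G_k1_O\|+|k|\,\|1_OG_k1_O\|\lesssim{\rm diam}\,O.
\end{equation}
The first is uniform in real $k.$ In the second, $O$ is a ball, ${\rm Im}\,k\ge0,$ and the norms are taken in $L^2.$

For $F\in{\cal N},$ stationary phase gives, when $|x|\ge1,$
\begin{equation}\label{cones}
F^\sharp(x,t)=\sum_\pm c_\pm(x,t\mp|x|),\qquad |\nabla_x^jc_\pm(x,s)|\lesssim|x|^{-1-j}\la s\ra^{-\infty}.
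\end{equation}
Moreover, $F^\sharp$ decreases rapidly outside any conic neighbourhood of the rays $x=t\theta$ with $k(\theta-\omega)\in{\rm supp}\,\hat F.$ These rays meet the plane $t=z-R$ where $\rho(x)=R$ and $x'=R\xi'/\xi_3.$ So $T_{-R}F$ is concentrated near this piece of the paraboloid, and
\begin{equation}\label{shell}
\begin{gathered}
|T_{-R}F|\lesssim R^{-1}\la\rho-R\ra^{-\infty},\qquad \|T_{-R}F\|_{L^r}\lesssim R^{\frac2r-1},\\
\|b(|x'|/R)T_{-R}F-T_{-R}b(\nu(D))F\|_{6/5}\lesssim R^{-1/3}.
\end{gathered}
\end{equation}

The operator ${\cal G}_k=e^{-ikz}G_ke^{ikz}$ is given by ${\cal G}_k\sigma(y)=\int e^{ik\rho(x-y)}(4\pi|x-y|)^{-1}\sigma(x)\,dx.$ In the coordinates $x-y=(\sqrt{\tau\tau'}e^{i\vartheta},(\tau-\tau')/2)$ one has $\rho(x-y)=\tau$ and $dx=\frac12|x-y|\,d\tau\,d\tau'd\vartheta.$ Thus
\begin{equation}\label{Pi}
{\cal G}_k\sigma(y)=\int_0^\infty e^{ik\tau}\Pi\sigma(y,\tau)\,d\tau,\qquad \Pi\sigma=\frac1{8\pi}\int_0^\infty\!\!\int_0^{2\pi}\sigma\,d\vartheta\,d\tau'.
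\end{equation}
Let $q^0=e^{-\varphi}\Delta e^\varphi$ with any real $\varphi\in C_c^\infty.$ Then $I+{\cal G}_kq^0$ is invertible in $L^\infty$ uniformly in ${\rm Im}\,k\ge0.$ Indeed, its kernel is trivial by Rellich's theorem for real $k\ne0,$ and by positivity of $\int e^{2\varphi}|\nabla v|^2$ for the other $k.$ Large ${\rm Im}\,k$ is covered by (\ref{Pi}), and large $|k|$ in a horizontal strip by (\ref{AH}). Uniform invertibility persists for complex $q$ with $\|\la x\ra^4(q-q^0)\|_\infty$ small. We call such $q$ {\it regular}, use (\ref{LS}) for all real $k,$ and define the Born approximation $\Phi(q)=q+Q(q)$ by
$$
\widehat{\Phi(q)}(k(\theta-\omega))=-4\pi{\cal A}_q(k,\theta).
$$
The map $\Phi$ preserves reality. It commutes with translations, with orthogonal maps of $x',$ and with the scaling $q\mapsto\lambda^2q(\lambda x).$ Hence
\begin{equation}\label{equiv}
Z\Phi(q)=\Phi'(q)Zq,\qquad Z\in\{\partial_1,\ \partial_2,\ \partial_3,\ \partial_\vartheta,\ x\cdot\nabla+2\}.
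\end{equation}

{\bf Remark 1.} The whole forward amplitude ${\cal A}_q(k,\omega)$ corresponds to the single point $\xi=0.$ So $\widehat{\Phi(q)}$ is in general discontinuous, and $\Phi(q)$ is not integrable, even for $q\in C_c^\infty.$ This is the counterpart of the extra constant $\int q$ in \cite{DB2}, and it is the reason for taking $m$ large.

\smallskip
Theorem~1 rests on three auxiliary assertions. Call a family $v_k(x),$ $k\in\R,$ {\it admissible with density} ${\mathfrak n}\in L^2(\R)$ if
$$
\Big\|\int c(k)e^{ik\gamma(x)}v_k(x)\,dk\Big\|_\E\le\|c\,{\mathfrak n}\|_{L^2(\R)}
$$
for all bounded $c$ and all real $\gamma$ with Lipschitz constant at most $1.$ In estimates one may assume that $v_k$ vanishes for $k$ outside a compact subset of $\R\setminus\{0\}.$

\smallskip
{\bf Proposition 2. }{\it (i) Let $q=e^{-\varphi}\Delta e^\varphi$ with real $\varphi\in C_c^\infty.$ For $f\in L^2(\R\times S^2)$ put
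\begin{equation}\label{v}
v_k=e^{-\varphi}\int_{S^2}f(k,\theta)u(x,k,-\theta)\,d\theta,\quad v(x,t)=\int e^{ikt}v_k\,dk,\quad \Gamma_\tau f=v(x,z+\tau).
\end{equation}
Then $v_k$ is admissible with density $C\|f(k,\cdot)\|,$ and $\Gamma_\tau$ is an isomorphism onto $\E.$ The constant $C$ and the bounds for $\Gamma_\tau^{\pm1}$ depend only on $\|\varphi\|_\infty.$

(ii) Any family $G_k\sigma_k$ is admissible with density $C\|\la x\ra\sigma_k\|_2.$

(iii) If $v_k$ is admissible with density ${\mathfrak n},$ and $\varpi\ge0$ is a weight, then
\begin{equation}\label{conebound}
\Big\|\int G_k(\varpi\sigma_k)\,v_k\,dk\Big\|_\E\lesssim\Big(\sup_x\int\frac{\varpi(y)^2}{|x-y|^2}\,dy\Big)^{1/2}\sup_k\|\sigma_k\|_2\,\|{\mathfrak n}\|_2.
\end{equation}}

{\it Proof.} By the eigenfunction expansion \cite{Ik}, $v$ runs over all finite energy solutions of $e^{2\varphi}v_{tt}=\nabla\cdot e^{2\varphi}\nabla v,$ and its energy is a fixed multiple of $\|f\|^2.$ For bounded $\gamma$ the energy equals the flux
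$$
\int e^{2\varphi}\Big(|\nabla[v(x,\gamma(x))]|^2+(1-|\nabla\gamma|^2)|v_t(x,\gamma(x))|^2\Big)dx.
$$
Truncating $\gamma$ and replacing $f$ by $cf$ gives admissibility.

Next take Cauchy data in $C_c^\infty$ and $\gamma=\tau+\max(-l,\min(z,l)),$ $l\to\infty.$ On the two flat parts of this surface, $v$ agrees with free waves having data in $C_c^\infty.$ Its derivatives there are $O(1/l)$ and are supported in a set of volume $O(l).$ So all the energy crosses the plane $t=z+\tau,$ and $\Gamma_\tau$ is bounded below.

In (ii), the function $\int c\,e^{ikt}G_k\sigma_k\,dk$ is the advanced potential of $\sigma(x,t)=\int c\,e^{ikt}\sigma_k\,dk.$ We may assume that $\gamma$ has Lipschitz constant less than $1.$ On $t=\gamma(x)$ this potential equals the difference of the advanced and retarded potentials of $\sigma1_{t>\gamma}.$ That difference is a free wave, whose energy is $\lesssim\|\la x\ra\sigma\|^2_{L^2(\R^4)}$ by (\ref{AH}). Its flux bound proves (ii).

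By (ii) and (\ref{LS}), $\Gamma_\tau$ is norm continuous along the path $s\varphi,$ $0\le s\le1.$ It is always bounded below, and it is onto for $s=0$ by (\ref{xi}). This completes (i).

The integral in (iii) equals $\int\varpi(y)F_y(x)(4\pi|x-y|)^{-1}dy,$ where $F_y(x)=\int\sigma_k(y)e^{ik|x-y|}v_k(x)\,dk.$ Put $H_y=|\nabla F_y|+|F_y|/|x-y|.$ Admissibility and Hardy's inequality give $\|H_y\|_2^2\lesssim\int|\sigma_k(y){\mathfrak n}(k)|^2dk.$ The gradient of our integral is at most $\int\varpi(y)H_y(x)|x-y|^{-1}dy.$ Apply the Cauchy--Schwarz inequality in $y$ and integrate in $x.$ $\hfill\Box$

\smallskip
Let ${\cal T}_k=(I+G_kq)^{-1}G_k.$ The Fourier transform of the derivative $\Phi^{(j)}(q)[W_1,\dots,W_j]$ is, up to sign, the sum over all orderings of the $W_i$ of
$$
\int u(x,k,-\theta)\,W_1{\cal T}_kW_2\cdots{\cal T}_kW_j\,u(\cdot,k,\omega)\,dx.
$$
Integrate against $f(k,\theta)$ and single out any one factor $W_i.$ On its left stands an admissible family, by (i) with $\varphi=0$ and by (ii). On its right stands $G_k\sigma_k$ or $e^{ikz}+G_k\sigma_k$ with $|\sigma_k|\lesssim\la x\ra^{-4}.$ Thus (iii) with $\varpi=\la y\ra^{-1}$ gives, for regular $q,$
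\begin{equation}\label{multi}
\|\Phi(q)\|_\HH\lesssim\|q\|_\HH,\qquad
\|\Phi^{(j)}(q)[W_1,\dots,W_j]\|_\HH\lesssim\|W_1\|_\HH\prod_{i\ge2}\|\la x\ra^4W_i\|_\infty.
\end{equation}
In the situation of (i), if $\Gamma^0$ denotes the operator $\Gamma_0$ for $\varphi=0,$ the case $j=1$ reads
\begin{equation}\label{transp}
e^{-2\varphi}\,\Phi'(q)^t\,\Gamma^0f=\int e^{-\varphi}u(x,k,\omega)\,v_k(x)\,dk.
\end{equation}

The second assertion shows how the mirrors produce the operator $M.$

\smallskip
{\bf Proposition 3. }{\it Fix $\alpha_+>0$ and $\ve>0.$ If $\delta$ is small enough and then $R$ is large enough, then
\begin{equation}\label{factor}
\Phi'(q_\alpha)^t=\Lambda_\alpha(I-\alpha M+E_\alpha)\Lambda'_\alpha,\qquad\|E_\alpha\|\le\ve,\qquad0\le\alpha\le\alpha_+,
\end{equation}
with $\Lambda_\alpha,$ $\Lambda'_\alpha$ invertible in $\E.$ All these operators are real, are norm continuous in $\alpha,$ and commute with orthogonal maps of $x'.$ For $\alpha=0,$ the operator $\Phi'(q_\alpha)$ stays invertible when $\delta$ is decreased to $0.$}

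\smallskip
{\it Proof.} Let $v_k$ be the family (\ref{v}) for $q_\alpha.$ For any family $w_k(x),$ denote by $[w]$ the norm of the operator $f\mapsto\int w_kv_k\,dk\in\E.$ We decompose $\psi^{-1}u$ in (\ref{transp}) and estimate each part in this norm. Note that
\begin{equation}\label{K}
(-\Delta+q_\alpha-k^2)\,\psi G_k\sigma=\psi\,(I-K_1-K_2)\sigma,\qquad K_j=2\nabla\varphi_j\cdot\nabla G_k.
\end{equation}
The constants in Step~1 are independent of $\delta,$ $g$ and large $R.$ In later steps, terms that tend to zero as $R\to\infty$ do so for fixed $\delta,$ uniformly in $\alpha.$

\smallskip
{\it Step 1. The flat mirror.} Let $u^{\rm fl}=e^{\varphi_2}(e^{ikz}+w_k)$ be the scattering solution for $\alpha=0,$ and define $w^1$ by $\delta w^1_k=2ikG_k(e^{ikz}\partial_z\varphi_2).$ We claim that
\begin{equation}\label{flat}
[w^1]\lesssim1,\qquad[w-\delta w^1]\lesssim\delta^2,\qquad|w_k|\lesssim R^{-1}\ \text{ on }\Sigma_1.
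\end{equation}
The family $w$ is analytic in $\delta,$ with linear term $\delta w^1.$ By Cauchy's estimates, with $v_k$ kept fixed, the first two bounds follow from $[w]\lesssim1$ for complex $\delta$ in a small fixed disc. We prove this, shifting $z$ so that the mirror lies in $|z|\le1.$

Put $\kappa=|k|+1/R.$ Write $O_R(\epsilon)$ for a function that is $O(\epsilon)$ together with each derivative $(R\nabla')^\beta.$ After Fourier transformation in $x',$ the kernel of $G_k$ is
\begin{equation}\label{weyl}
\frac i{2\mu}e^{i\mu|z-y_3|},\qquad\mu=\sqrt{(k+i0)^2-|\xi'|^2},\quad{\rm Im}\,\mu\ge0.
\end{equation}
So $\partial_zG_k$ is bounded from $L^1_zL^2_{x'}$ to $L^\infty_zL^2_{x'}.$ Since $\nabla'\varphi_2=O(\delta/R),$ this and (\ref{AH}) give $\|K_2\|\lesssim|\delta|$ in $L^2(\Sigma_2).$ Hence $w=G_k\sigma$ with $\sigma=(I-K_2)^{-1}2ike^{ikz}\partial_z\varphi_2.$ Commuting with $R\nabla'$ gives $\|(R\nabla')^\beta\sigma\|_2\lesssim|k|R,$ and then (\ref{weyl}) gives $w=O_R(|k|/\kappa)$ and $\partial_zw=O_R(|k|).$ The function $y=e^{ikz}+w$ solves $\nabla\cdot e^{2\varphi_2}\nabla y+k^2e^{2\varphi_2}y=0.$ Therefore
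$$
\sigma=\partial_z\sigma'+\sigma'',\qquad\sigma'=(e^{2\varphi_2}-1)\partial_zy=O_R(|k|),\qquad\sigma''=O_R(|k|\kappa),
$$
with both terms supported in $\Sigma_2.$ The projections of $\Sigma_1$ and $\Sigma_2$ to the $x'$-plane are at distance $\gtrsim R.$ Integration by parts in the horizontal variables now gives $|w|\lesssim\kappa|k|R\la kR\ra^{-\infty}\lesssim1/R$ on $\Sigma_1.$

Split the $k$-axis into $I_{1/R}=[-1/R,1/R]$ and $I_\lambda=\{\lambda/2<|k|\le\lambda\},$ $\lambda=2^j/R,$ $j\ge1.$ If $\varsigma_k=O_R(1)$ is supported in $|x'|\le R,$ $|z|\le d,$ where $1\le d\le2R,$ then
\begin{equation}\label{wedge}
[1_{I_\lambda}G_k\varsigma_k]\lesssim\frac d\lambda\Big(1+\frac{\sqrt{\log R}}{\lambda R}\Big).
\end{equation}
Indeed, for $\lambda>1/R$ consider first the part $\chi(8D'/\lambda)\varsigma_k,$ and put $\xi'=k\theta'$ in (\ref{weyl}). This represents its potential as an integral, over $|y_3|\le d$ and $|\theta'|\le1/2,$ of functions $c(k)e^{ik\gamma(x)}.$ Here $\gamma=\theta'\cdot x'+\sqrt{1-|\theta'|^2}\,|z-y_3|$ and $|c|\lesssim\lambda R^2\la\lambda R\theta'\ra^{-\infty}.$ Admissibility gives the bound $d/\lambda.$ To the remaining part, which is all of $\varsigma_k$ if $\lambda=1/R,$ apply (\ref{conebound}) with $\varpi=\la y'/R\ra^{-1}1_{|y_3|\le d}.$ This gives $\sqrt{d\log R}\cdot R\sqrt d\,(\lambda R)^{-2}.$

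For $\lambda\le1$ put $\ell=-\chi(\lambda z)\int_{-\infty}^z\sigma'.$ Then $w-\ell=G_k(\sigma''+O_R(\lambda^3)),$ where the last term is supported in $|z|\le2/\lambda.$ By (\ref{wedge}),
$$
[1_{I_\lambda}(w-\ell)]\lesssim\lambda+R^{-1}\sqrt{\log R}.
$$
If $|c(k)|\le|k|1_{I_\lambda}$ and $\|f\|=1,$ energy conservation shows that $V=\int cv_k\,dk$ satisfies $\|V\|_2\lesssim1$ and $\|\nabla V\|_2\lesssim\lambda.$ Hence $\sup_z\|V(\cdot,z)\|_2\lesssim\sqrt\lambda.$ Expand $\sigma'$ in a Fourier integral in $x'.$ The term $\sigma'v_k$ of $\nabla(\ell v_k)$ then contributes $O(\sqrt\lambda),$ and the other terms contribute $O(\lambda).$ So $[1_{I_\lambda}\ell]\lesssim\sqrt\lambda,$ and the sum over $\lambda\le1$ is bounded.

For $\lambda>1$ put $\ell=(e^{-\varphi_2}-1)e^{ikz}.$ The function $u^{\rm fl}-e^{ikz}=-G_k(q_0u^{\rm fl})$ and its gradient are $O_R(1)$ by (\ref{weyl}). So $w-\ell=e^{-\varphi_2}(u^{\rm fl}-e^{ikz})=G_k\varsigma_k$ with $\varsigma_k=O_R(1)$ supported in $\Sigma_2,$ and (\ref{wedge}) can be summed over $\lambda>1.$ Finally, let $V(x,t)$ be the part of $v$ with $k$ in the union of these $I_\lambda.$ Then $\|V(x,z)\|_{L^2(|z|\le1)}\lesssim\sup_t(\|V\|_2+\|V_t\|_2)\lesssim1,$ so $(e^{-\varphi_2}-1)V(x,z)$ is bounded in $\E.$ This proves (\ref{flat}).

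\smallskip
{\it Step 2. The parabolic mirror.} Put $u^{\rm par}=-G_k(e^{ikz}\Delta\varphi_1).$ Removing the cutoffs from $\varphi_1$ changes $u^{\rm par}$ by $O(R^{-\infty}),$ both in $L^\infty$ and, by (\ref{conebound}), in $[\,\cdot\,].$ For a free wave $y$ one has $(\partial_t^2-\Delta)(1_{t>z}y)=2\delta_0(t-z)\,\partial_z[y(x,z)],$ where $\delta_0$ is the Dirac measure. Hence, up to this error,
$$
u^{\rm par}=g\int_z^\infty e^{ikt}h^\sharp(x,t-R)\,dt.
$$
So $u^{\rm par}=O(1/R)$ on $\Sigma_1.$ On $\Sigma_2$ the integrand is negligible with all derivatives, because the rays of $h^\sharp$ point downwards and could reach $\Sigma_2$ only at $t=R-|x|<z-R/10.$ Multiplication by $e^{-\varphi_1}$ is $I+o(1)$ in $\E,$ since $\|\varphi_1\|_\infty+\|\nabla\varphi_1\|_3\to0.$ We claim that, in operator norm,
\begin{equation}\label{par}
\int\psi^{-1}u^{\rm par}v_k\,dk=g\int_{z-R}^\infty h^\sharp(x,t)v(x,t+R)\,dt+o(1)=gA\Gamma_Rf+o(1).
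\end{equation}
Only the last equality needs proof. For $|x|\ge l,$ insert (\ref{cones}) and use $s=t\mp|x|$ as the integration variable. The flux bound on cones and Hardy's inequality show that this region contributes $O(1/l),$ apart from the derivative of the lower limit. That derivative contributes $\lesssim\|T_{-R}h\|_3\|\Gamma_0f\|_6=o(1).$

For $|x|\le3l,$ the lower limit may be replaced by $-\infty,$ and $v$ solves the free wave equation. Applying $\Delta$ and moving $\partial_t^2$ onto $h^\sharp$ shows that the integral is bounded in $H^2(|x|<2l).$ For free waves, these two observations prove that $A$ is compact. Now let $R\to\infty$ along a sequence, with $\|f\|\le1.$ Along a subsequence, $v(x,t+R)$ converges weakly to a free wave $F^\sharp,$ and $\Gamma_Rf\rightharpoonup F.$ Then both the integral and $A\Gamma_Rf$ converge to $AF$ in $\E.$ This proves (\ref{par}).

\smallskip
{\it Step 3. Interaction of the mirrors.} We need the following fact. Fix $\epsilon>0,$ and let $O\subset O'$ be concentric balls of radii $\epsilon R$ and $2\epsilon R,$ centred in $|x|\le2R.$ Then, uniformly in $k\in\R,$
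\begin{equation}\label{noconc}
(\Delta+k^2)y=0\ \text{ in }O'\quad\Longrightarrow\quad\|y\|_{L^2(O\cap\Sigma_1)}\le o(1)\|y\|_{L^2(O')}.
\end{equation}
Otherwise, after rescaling by $R,$ a weak limit of the normalized measures $|y|^2dx$ would charge a compact piece of a paraboloid. For bounded $kR$ this contradicts elliptic regularity. For $|k|R\to\infty$ the limit is the projection of a semiclassical measure on the unit sphere bundle, locally invariant under motion along straight lines \cite[Ch.~5]{Zw}. Averaging along this motion shows that it cannot charge a set that meets every line in at most two points.

Let $K_{ij}$ be $K_i$ acting from $L^2(\Sigma_j)$ to $L^2(\Sigma_i).$ As in Step~1, $K_{22}=O(\delta)$ and $K_{21}=O(\delta\sqrt R).$ To estimate $K_{11},$ cover $\Sigma_1$ by balls $O$ with bounded overlap, and recall that $\nabla\varphi_1=O(1/R).$ Sources inside $O'$ contribute $O(\epsilon)$ by (\ref{AH}). Sources outside $O'$ contribute $o(1)$ by (\ref{AH}) and (\ref{noconc}). Hence $K_{11}=o(1).$

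The kernel of $G_k$ satisfies $(z-y_3)\nabla'G_k=(x'-y')\partial_zG_k.$ So (\ref{weyl}) shows that $\nabla G_k$ has norm $O(\sqrt R)$ from $L^2(\Sigma_2)$ to $L^2(|x|\le2R,\ z\le0.4R).$ By (\ref{noconc}), $K_{12}=o(R^{-1/2}).$ Consequently $\|K_1+K_2\|\le1/2$ for the norm $\|\sigma\|_{L^2(\Sigma_1)}+R^{-1/2}\|\sigma\|_{L^2(\Sigma_2)}.$

Now compute
$$
(-\Delta+q_\alpha-k^2)(u^{\rm fl}+u^{\rm par})=1_{\Sigma_1}q_\alpha w+|\nabla\varphi_1|^2e^{ikz}+q_\alpha u^{\rm par}.
$$
By (\ref{shell}) and Steps~1 and~2, this is $O(1/R)$ in $L^2(\Sigma_1)$ and $O(R^{-\infty})$ in $L^2(\Sigma_2).$ By (\ref{K}), $u=u^{\rm fl}+u^{\rm par}+\psi G_k\sigma$ with $\|\sigma\|_2\lesssim R^{-1/2},$ uniformly in $k.$ Since $\int_{\Sigma_1\cup\Sigma_2}|x-y|^{-2}dy\lesssim R^{1/10}\log R,$ estimate (\ref{conebound}) gives $[G_k\sigma]=o(1).$

Put $U=\Gamma_R\Gamma_0^{-1},$ and define the uniformly bounded operator $E$ by $E\Gamma_0f=\int w^1_kv_k\,dk.$ We have proved that
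\begin{equation}\label{L}
{\cal L}:=\psi^{-2}\Phi'(q_\alpha)^t\,\Gamma^0\Gamma_0^{-1}=I+E'+gAU,\qquad E'=\delta E+O(\delta^2)+o(1).
\end{equation}

{\it Step 4. Closing the loop.} Fix $Y\in{\cal N},$ and let $F=\Gamma_0f$ with $\|f\|\le1.$ We show that, uniformly in $f,$
\begin{equation}\label{weak}
\la UF,Y\ra=\la F,T_{-R}Y\ra+o(1),\qquad\la UEF,Y\ra=\la BF,Y\ra+o(1).
\end{equation}
Apply Green's formula to $\psi v$ and a free wave $y$ between two planes of the form $t=t_0\pm z.$ The flux through such a plane is $\pm2\int\psi v\,\partial_z[y(x,t_0\pm z)]\,dx.$ Two fluxes differ by at most the integral of $|q_\alpha\psi vy|$ over the region between the planes. We make two choices:
\begin{itemize}
\item $y=(\partial_z^{-1}Y)^\sharp(x,t-R),$ with the planes $t=z$ and $t=z+R;$
\item $y=(\partial_z^{-1}Y)^\sharp(x,-t),$ with the planes $t=z$ and $t=R+2s-z,$ where $|s|\le1.$
\end{itemize}
In both cases $y$ decreases rapidly between the planes, since its rays are not vertical. Over $\Sigma_2$ it is negligible, because there $|x|>0.6R$ while its time argument is at most $R/2+3$ in modulus. Over $\Sigma_1,$ formula (\ref{cones}) and the $L^6$ bound for $v$ on cones give a contribution $\lesssim R^{-1}\|q_\alpha\|_{L^{6/5}(\Sigma_1)}\lesssim R^{-1/3}.$ By (\ref{shell}), the factor $\psi$ may be dropped from the fluxes. The first choice gives the first formula in (\ref{weak}). The second, compared with the same identity for the free wave $F^\sharp,$ gives
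\begin{equation}\label{refl}
\la v(x,R+2s-z),T_{-R-2s}Y\ra=\la JF,Y\ra+o(1).
\end{equation}

Put $z_s=R/2+s,$ and let $\bar b(x',\varrho)$ be the mean of $b(|\cdot|/R)$ over the circle of radius $\varrho$ about $x'.$ Polar coordinates and one integration by parts in the definition of $w^1$ give
\begin{multline*}
EF=-\int p'(s)\Big(b(|x'|/R)\,v(x,z_s+|z-z_s|)\\
+\int_{|z-z_s|}^\infty v(x,z_s+t)\,\partial_t\bar b\big(x',\sqrt{t^2-(z-z_s)^2}\big)\,dt\Big)ds.
\end{multline*}
We pair this with $T_{-R}Y,$ so only $|x|\lesssim R$ matters. The function $\bar b$ is smooth in $(x'/R,\varrho^2/R^2),$ and $\int p'=0.$ So, after integration in $s,$ the time kernel of the second term is $O(1/R)$ within distance $2$ of the front $t=R/2+|z-R/2|.$ It is $O(R^{-2})$ on a further interval of length $O(R),$ and zero elsewhere. This term is therefore $O(1/R)$ in $L^6,$ and by (\ref{shell}) it contributes $O(R^{-1/3}).$

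In the first term, $b(|x'|/R)T_{-R}Y$ is negligible for $z>0.45R,$ so $z_s+|z-z_s|$ may be replaced by $R+2s-z.$ By (\ref{shell}) and (\ref{refl}),
$$
\la EF,T_{-R}Y\ra=-\int p'(s)\la JF,T_{2s}b(\nu(D))Y\ra\,ds+o(1)=\la BF,Y\ra+o(1).
$$
Together with the first formula in (\ref{weak}), applied to $EF,$ this proves the second.

The class ${\cal N}$ is dense in $\HH,$ the operators $T_{-R}$ tend weakly to zero, and $A$ is compact. So (\ref{weak}) implies $AUA\to0$ and $AUE\to M$ in norm. In particular $(gAU)^2\to0,$ and $I-gAU$ is invertible. From (\ref{L}) and $g\delta=\alpha,$
$$
(I-gAU)\,{\cal L}\,(I+E')^{-1}=I-\big(gAUE'+(gAU)^2\big)(I+E')^{-1}=I-\alpha M+O(\delta)+o(1).
$$
This is (\ref{factor}). Continuity in $\alpha$ follows from (\ref{multi}) and Proposition~2(ii), and the symmetries are clear. For $\alpha=0,$ Step~1 gives ${\cal L}=I+O(\delta),$ which proves the last claim. $\hfill\Box$

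\smallskip
The third assertion removes the obstacle described in Remark~1.

\smallskip
{\bf Proposition 4. }{\it For each $s\ge12$ there are $m_0$ and $n_0$ with the following property. Let $P$ be the projection that removes the harmonics $e^{ij\vartheta},$ $|j|<m_0.$ Let $q$ range over regular Schwartz potentials near a fixed $q^0,$ with $\|\la x\ra^sZ^\beta q\|_2\lesssim1$ for all products of at most $n_0$ operators from (\ref{equiv}). Then $\|\la x\ra^{s+1/8}PQ(q)\|_2\lesssim1.$}

\smallskip
{\it Proof.} Put $a_k=e^{-ikz}u(\cdot,k,\omega)-1=-(I+{\cal G}_kq)^{-1}{\cal G}_kq.$ By (\ref{Pi}), $\int|\partial_\tau\Pi q|\,d\tau\lesssim\int|\nabla q|\,|x'-y'|^{-1}dx.$ Hence $\|a_k\|_\infty\lesssim\la k\ra^{-1}$ for ${\rm Im}\,k\ge0.$ By the Paley--Wiener theorem, $a_k=\int_0^\infty e^{ik\tau}a(y,\tau)\,d\tau$ with $a\in L^\infty_yL^2_\tau,$ and
\begin{equation}\label{volt}
a(y,\tau)=-\Pi q(y,\tau)-\int_{\rho(x-y)<\tau}\frac{q(x)\,a(x,\tau-\rho(x-y))}{4\pi|x-y|}\,dx.
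\end{equation}
Let $S=y\cdot\nabla+\tau\partial_\tau.$ Differentiating the equation along the symmetries in (\ref{equiv}) bounds the derivatives of $a$ by $\nabla$ and $S$ in $L^\infty_yL^2_\tau,$ up to any fixed order, if $n_0$ is large. The equation also gives $|a_k|+|\nabla a_k|\lesssim\la y\ra^{-1}.$

For a function $\Theta(y,\tau)$ on $\tau>0$ put
$$
w[\Theta](x)=\int\frac{\Theta(y,\rho(x-y))}{4\pi|x-y|}\,dy,\qquad\Theta_k=\int_0^\infty e^{ik\tau}\Theta\,d\tau.
$$
The Fourier transform of $-2\partial_zw[\Theta]$ at $\xi$ is $\hat\Theta_k(\xi)$ with $k=k(\xi).$ It suffices to check this for $\Theta=\sigma(y)e^{i\lambda\tau},$ ${\rm Im}\,\lambda>0,$ where it follows because $e^{i\lambda\rho}/(4\pi|x|)$ has transform $(|\xi|^2-2\lambda\xi_3)^{-1}.$ Using (\ref{xi}) and (\ref{AH}), we get
\begin{equation}\label{w}
Q(q)=-2\partial_zw[qa],\qquad\|\nabla w[\Theta]\|_2\lesssim\|\la y\ra^{\frac12+\ve}\Theta\|_2,\qquad x\cdot\nabla w[\Theta]=w[(S+2)\Theta].
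\end{equation}
Thus $Q(q)$ is bounded in $L^2.$ It remains to show that $PQ(q)$ has norm $O(r^{-s-1/5})$ in $L^2(r\le|x|\le2r)$ for large $r.$ We choose $\ve$ small in terms of $s,$ then $m_0,$ then $n_0.$ Put $r_1=r^{1-2\ve}.$

\smallskip
{\it Distant sources.} Let $\Theta=(1-\chi(y/r_1))qa.$ In (\ref{xi}), use $|\xi|\le2|k|$ for $|k|\le1,$ and treat $\xi$ as a gradient for $|k|>1.$ Then (\ref{AH}) gives
$$
\|\partial_zw[\Theta]\|_2^2\lesssim\int\la k\ra^{-2}\big\|\la y\ra^{3/4}(|\Theta_k|+|\nabla\Theta_k|)\big\|_2^2\,dk\lesssim r_1^{-2s-1/2},
$$
which is sufficient. Split the remaining source $\chi(y/r_1)qa$ by a smooth dyadic partition $\chi_\varrho(y'),$ where $\la y'\ra\sim\varrho\lesssim r_1.$ For each $\varrho$ put $\tau_0=r^{\ve-1}\varrho^2.$ Split further into the piece cut off by $\chi(\tau/\tau_0)$ and dyadic pieces $\tau\sim\tau_1$ with $\tau_0\le\tau_1\lesssim r.$ There are $O(\log^2r)$ pieces. Below, the exponent in $r^C$ is absolute.

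\smallskip
{\it Large delays.} Let $\Theta$ be the $y_3$-derivative of a piece with $\tau\sim\tau_1.$ Since $\tau\partial_\tau=S-y\cdot\nabla,$ Sobolev's inequality in $\tau$ gives $|S^j\Theta|\lesssim r^C.$ Write
$$
w[\Theta]=\frac1{2\pi}\iint\Theta(y,\tau)\,\delta_0\big(|x'-y'|^2+2\tau(z-y_3)-\tau^2\big)\,dy\,d\tau
$$
and substitute $y=\tau\zeta,$ which turns $S$ into $\tau\partial_\tau.$ For fixed $|x'|$ and $z$ we obtain $w[\Theta]=\int\Psi_\zeta(x'\cdot\zeta')\,d\zeta,$ where
$$
\Psi_\zeta(\lambda)=\frac1{4\pi}\int\tau^2\Theta(\tau\zeta,\tau)\,\delta_0(H(\tau)+z-\lambda)\,d\tau,\qquad H=\frac{|x'|^2}{2\tau}+\frac\tau2(|\zeta'|^2-1-2\zeta_3).
$$
Put $H_0=|x'|^2/\tau_1+\tau_1.$ On the support, $\tau_1(|\zeta'|^2+|\zeta_3|)\lesssim r^{1-\ve},$ so $|x'||\zeta'|\lesssim(H_0r^{1-\ve})^{1/2}.$ If $\Psi_\zeta(\lambda)\ne0$ for some $|\lambda|\le|x'||\zeta'|,$ then $|x|\lesssim H_0+r^{1-\ve},$ so $H_0\gtrsim r.$ It follows that $|\tau H'|\sim H_0$ and $|(\tau\partial_\tau)^jH|\lesssim H_0.$ Therefore $|\Psi_\zeta^{(j)}|\lesssim r^CH_0^{-j},$ while $|x'\cdot\zeta'|\lesssim r^{-\ve/2}H_0.$ The projection $P$ annihilates polynomials in $x'\cdot\zeta'$ of degree less than $m_0.$ Taylor's formula gives
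\begin{equation}\label{taylor}
|Pw[\Theta]|\lesssim r^{C-m_0\ve/2},
\end{equation}
which is sufficient for large $m_0.$

\smallskip
{\it Small delays.} Take a cutoff $\tilde\chi(x')$ at scale $\varrho,$ supported where $\la x'\ra\sim\varrho$ and equal to $1$ within distance $\varrho/4$ of ${\rm supp}\,\chi_\varrho.$ Put $l=r_1/\varrho,$ $l'=\max(l,\varrho)$ and
$$
q^*=q-q(1-\tilde\chi)\chi(x/r_1),\qquad q^\circ=q\tilde\chi\,\chi(x/l).
$$
For these two potentials, the integral operator in (\ref{volt}) on $0<\tau<4\tau_0$ has norm $\lesssim\min(\tau_0,1/\varrho)=o(1),$ both in $L^\infty_yL^2_\tau$ and in $L^\infty.$ Let $a^*$ and $a^\circ$ be the solutions. If $|x|,|y|\le2r_1$ and $\rho(x-y)\le4\tau_0,$ then $|x'-y'|\lesssim r^{-\ve/2}\varrho.$ Since $\rho$ is subadditive, $q=q^*$ on the domain of dependence of our piece, and so $a=a^*$ on its support. The piece is thus $\Theta^1+\Theta^2,$ where, omitting the three common cutoffs,
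$$
\Theta^1=q(a^*-a^\circ)+q(1-\chi(y/l))a^\circ,\qquad\Theta^2=q\chi(y/l)a^\circ.
$$

The Cauchy--Schwarz inequality in (\ref{Pi}), with the weight $\la x\ra^{2\ve}\la x-y\ra,$ gives $\|\Pi\sigma\|_{L^\infty_yL^2_\tau}\lesssim\|\la x\ra^\ve\sigma\|_{L^2\cap L^\infty}.$ The functions $q^*,$ $q^\circ$ are supported in $\la x\ra\gtrsim\varrho,$ and their difference in $\la x\ra\gtrsim l'.$ So, for $j=0,1,$ the $L^\infty_yL^2_\tau$ norms of $S^ja^\circ$ and $S^j(a^*-a^\circ)$ are $O(\varrho^{\ve-s})$ and $O(l'^{\,\ve-s}).$ Consequently
$$
\|\la y\ra^{\frac12+\ve}S^j\Theta^1\|_2\lesssim r^{2\ve}\sqrt{l'}\,(l'\varrho)^{-s}.
$$
For $|x|\sim r,$ the function $w=w[\Theta^1]$ is supported where $z\sim-r$ and $|x'|\lesssim\sqrt{r\tau_0}.$ Use $z\partial_zw=x\cdot\nabla w-x'\cdot\nabla'w,$ then Poincar\'e's inequality in $x'$ for $x\cdot\nabla w,$ then (\ref{w}). Since $\varrho\sqrt{l'}\le(l'\varrho)^{3/4}$ and $l'\varrho\ge r_1,$ we get the sufficient bound
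$$
\|\partial_zw\|_{L^2(|x|\sim r)}\lesssim\sqrt{\tau_0/r}\;r^{2\ve}\sqrt{l'}\,(l'\varrho)^{-s}\lesssim r^{3\ve-1}r_1^{3/4-s}.
$$

For $\Theta^2$ we may assume $l\gtrsim\varrho,$ since otherwise $q^\circ=0.$ As $q^\circ\in C_c^\infty,$ the function $a^\circ$ is smooth up to $\tau=0$ and solves the Goursat problem for $2\partial_\tau\partial_za^\circ=(\Delta-q^\circ)a^\circ;$ see \cite[Proposition~1.1]{RS1}. Its derivatives $a^{(j)}=\partial_\tau^ja^\circ|_{\tau=0}$ satisfy
$$
a^{(j)}=\frac12\int_{-\infty}^z(\Delta-q^\circ)a^{(j-1)}\,dz,\qquad a^{(-1)}=1.
$$
For $j\ge0$ they are supported where $\la x'\ra\sim\varrho$ and $z\ge-2l.$ We claim that $|Z^\beta a^{(j)}|\lesssim(l/\varrho)^j$ for $z\lesssim l.$ For $j=0,$ and for bounded $\varrho,$ this is immediate. For larger $\varrho$ write
$$
\Delta'=\nabla'\cdot\Big(\frac{x'}{|x'|^2}(x\cdot\nabla-z\partial_z)+\frac{x'^\perp}{|x'|^2}\partial_\vartheta\Big)
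$$
and integrate the term $z\partial_z$ by parts. Each step of the recursion then costs two derivatives $Z$ and a factor $l/\varrho,$ which proves the claim.

The function $\partial_\tau^ja^\circ$ solves (\ref{volt}) for $q^\circ,$ with the free term replaced by $2\Pi\partial_za^{(j)}.$ Solving by iteration in the region $z+\tau/2\lesssim l,$ and using $\tau_0l/\varrho=r^{-\ve},$ we find that $\Theta=\partial_{y_3}\Theta^2$ obeys $|\partial_\tau^j\Theta|\lesssim r^C\tau_0^{-j}.$ For fixed $|x'|,$ $z$ and $y,$ the integrand of $w[\Theta]$ is a function of $\lambda=x'\cdot y',$ whose $j$th derivative is $O(r^C(r\tau_0)^{-j}).$ Also $|\lambda|\lesssim\varrho\sqrt{r\tau_0}=r^{-\ve/2}r\tau_0.$ Taylor's formula gives (\ref{taylor}) again. $\hfill\Box$

\smallskip
{\it Proof of Theorem~1.} Put $s=N+13,$ and take $m_0,$ $n_0$ and $P$ from Proposition~4 for the exponent $s-1/16.$ Let $X$ be the completion of the Schwartz class in the norm
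$$
\|q\|_X=\|\la x\ra^sq\|_2+\sum_{|\beta|\le n}\|Z^\beta q\|_\HH.
$$
Each $Z$ is skew-symmetric up to a constant, and $|Z\la x\ra|\lesssim\la x\ra.$ So integration by parts gives the interpolation inequality
\begin{equation}\label{interp}
\|\la x\ra^{s(1-|\beta|/(n-1))}Z^\beta q\|_2\lesssim\|q\|_X,\qquad|\beta|\le n-1.
\end{equation}
Fix $n\ge40$ with $sn_0/(n-1)\le1/16.$ Let $q$ be a Schwartz function in a small complex $X$-ball about some $q^0.$ Proposition~4 bounds $\la x\ra^{s+1/16}PQ(q)$ in $L^2.$ By (\ref{equiv}), $Z^\beta\Phi(q)$ is a sum of terms $\Phi^{(j)}(q)[Z^{\beta_1}q,\dots,Z^{\beta_j}q].$ For $|\beta|\le n,$ all factors but one have order at most $n/2,$ and these are $O(\la x\ra^{-4})$ by (\ref{interp}). So (\ref{multi}) bounds $\|P\Phi(q)\|_X.$ The same argument with larger $n$ shows that all $\la x\ra^sZ^\beta P\Phi(q)$ lie in $L^2,$ whence $P\Phi(q)\in X$ by truncation.

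The map $P\Phi$ is thus bounded, and its Fourier transform is pointwise holomorphic on complex lines. By Cauchy's estimates it extends analytically to the ball, with values in $X.$ The same holds for $\la x\ra^{s+1/16}PQ,$ with values in $L^2.$

We solve the equation
\begin{equation}\label{main}
P\Phi(q_\alpha+W)=0,\qquad W\in X_m.
\end{equation}
Its left side belongs to $X_m$ and vanishes for $W=0,$ since $q_\alpha$ is axisymmetric. Its derivative at $W=0$ is $L_\alpha=\Phi'(q_\alpha).$ Choose $0<\alpha_-<1/\eta<\alpha_+$ so that $I-\alpha M$ is invertible in $\E_m$ for all other $\alpha\in[\alpha_-,\alpha_+].$ Fix $\delta$ and $R$ by Proposition~3, with $\ve$ small. Then $L_\alpha$ is Fredholm of index zero in $\HH$ and in $\HH_m$ for $0\le\alpha\le\alpha_+.$ In particular, with finitely many $\chi_i\in C_c^\infty,$
\begin{equation}\label{fred}
\|Y\|_\HH\lesssim\|L_\alpha Y\|_\HH+\sum_i|\la\chi_i,Y\ra|.
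\end{equation}

Apply (\ref{fred}) to $Y=Z^\beta W$ and use induction on $|\beta|,$ estimating the commutators by (\ref{equiv}) and (\ref{multi}). For $W\in X_m$ this gives
$$
\|W\|_X\lesssim\|L_\alpha W\|_X+\|\la x\ra^sPQ'(q_\alpha)W\|_2+\sum_{i,\beta}|\la\chi_i,Z^\beta W\ra|.
$$
The last two terms are compact seminorms, since $PQ'(q_\alpha)$ gains the weight $\la x\ra^{1/16}$ and maps $X_m$ into $H^1.$ Hence $L_\alpha$ is semi-Fredholm in $X_m.$ The same holds along the path that decreases first $\alpha$ and then $\delta$ to $0.$ This path ends at the identity, so the index in $X_m$ is zero as well.

Choose a finite-dimensional space ${\cal Y}\subset X_m$ with $L_\alpha\HH_m+{\cal Y}=\HH_m$ for $\alpha_-\le\alpha\le\alpha_+.$ The preimage ${\cal Y}_\alpha\subset\HH_m$ of ${\cal Y}$ has dimension $d=\dim{\cal Y}.$ The induced map $X_m\to X_m/{\cal Y}$ has index $d,$ and its kernel lies in ${\cal Y}_\alpha.$ So it is onto, and its kernel equals ${\cal Y}_\alpha.$

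Take a continuous frame in ${\cal Y}_\alpha.$ The product of the signs of $\det(L_\alpha:{\cal Y}_\alpha\to{\cal Y})$ at $\alpha_\pm$ is the {\it parity} of the path $L_\alpha$ in $\HH_m.$ By \cite{FP}, parity is unchanged under homotopies with invertible ends and under multiplication by paths of invertible operators. For compact perturbations of the identity, it is the product of the Leray--Schauder degrees at the ends. By (\ref{factor}) and the odd multiplicity of $\eta,$ the parity is $-1.$

By the implicit function theorem, the small solutions of $P\Phi(q_\alpha+W)\in{\cal Y}$ are parametrized by a neighbourhood of zero in ${\cal Y}_\alpha.$ Equation (\ref{main}) then becomes a continuous family of equations in $\R^d,$ whose Jacobians at the origin have opposite signs at $\alpha_\pm.$ By homotopy invariance of the Brouwer degree, every small sphere contains a solution for some $\alpha.$ So (\ref{main}) has arbitrarily small solutions $W\ne0,$ and (\ref{interp}) gives $\sup\la x\ra^N|W|\lesssim\|W\|_X.$

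The function $\Phi(q_\alpha+W)$ contains only harmonics divisible by $m\ge m_0.$ Therefore (\ref{main}) says that it is axisymmetric. Since $\Phi$ commutes with rotations about the axis, it takes the same value on all the potentials (\ref{family}). Their amplitudes agree almost everywhere, and by continuity everywhere, including $\theta=\omega.$ $\hfill\Box$

\smallskip
{\it Proof of Proposition~1.} The operator $J$ takes $e^{ik(\theta-\omega)\cdot x}$ to $e^{ik(\theta+\omega)\cdot x},$ which replaces $k$ by $-k$ and $\nu$ by $1/\nu.$ Hence
$$
M=AJe(D),\qquad e(\xi)=-b(1/\nu(\xi))\int p'(s)e^{-2ik(\xi)s}ds,
$$
and (\ref{xi}) gives
\begin{equation}\label{AJ}
AJe^{ik(\theta-\omega)\cdot x}=\frac{k^2}{4\pi^2}\int_{S^2}\hat h(k(\zeta-\omega))(1-\zeta_3)\,e^{ik(\theta+\zeta)\cdot x}\,d\zeta.
\end{equation}
Describe frequencies by the pair $(|\xi'|,\xi_3).$ For $k=1$ and $\theta=(4/5,0,3/5),$ the input frequency in (\ref{AJ}) is $\xi^0=(4/5,-2/5),$ and $1/\nu(\xi^0)=1/2.$

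Exactly two vectors $\zeta$ give the mirror image $(4/5,2/5)$ as output. They have $\zeta_3=-1/5,$ so $\nu(\zeta-\omega)=\sqrt{2/3}\in(0.7,0.9).$ The polar angles of $\theta'+\zeta'$ are $\pm\vartheta_0,$ where $\cos\vartheta_0=1/4.$ Since $\zeta'$ is not parallel to $\theta',$ the map from $\zeta$ to the output pair is a local diffeomorphism at both points. Choose $\hat h$ real, even and nonzero at $\zeta-\omega.$ An output close to $\xi^0$ itself would require $\zeta$ close to $-\omega,$ where $\hat h(\zeta-\omega)=0.$

Fix an even $j\ge m_0$ with $\cos j\vartheta_0\ne0;$ if some $j$ fails, then $2j$ works. Real functions in the harmonic $\cos j\vartheta$ have Fourier transforms $f(|\xi'|,\xi_3)\cos j\vartheta,$ where changing the sign of $\xi_3$ conjugates $f.$ Let $O$ be a small closed disc about $\xi^0,$ and suppose that $e$ is real and supported in $O$ and its mirror image. Then $MF$ depends only on $f|_O.$ By (\ref{AJ}), $M$ acts on this restriction as the real-linear operator
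\begin{equation}\label{red}
f\mapsto\int_O\varkappa(\cdot,\xi)\,e(\xi)\,\overline{f(\xi)}\,d\xi.
\end{equation}
The kernel $\varkappa$ is continuous and independent of $e,$ and $\varkappa_0=\varkappa(\xi^0,\xi^0)$ is a nonzero multiple of $\cos j\vartheta_0.$ The operator (\ref{red}) in $C(O)$ has the same nonzero eigenvalues and multiplicities as $M$ in this harmonic.

The functions $k$ and $\nu$ are coordinates near $\xi^0.$ Allowing for the moment a real Schwartz function $p,$ we can take $e\ge0$ with $\int_Oe=1.$ As $O$ shrinks, (\ref{red}) differs by $o(1)$ in norm from $f\mapsto\varkappa_0\int_Oe\bar f.$ The latter operator has the simple eigenvalues $\pm|\varkappa_0|,$ no other nonzero spectrum, and resolvent bounds independent of $O.$ So for small $O$ the operator (\ref{red}) has a simple positive eigenvalue.

This eigenvalue persists when $p$ is replaced by a function in $C_c^\infty(\R)$ whose derivative is close to $p'$ in $L^1.$ A common dilation of $p$ and $h$ then puts ${\rm supp}\,p$ in $(-1,1)$ and replaces $M$ by a positive multiple of a similar operator. Call the resulting eigenvalue $\eta.$ By compactness, $\eta$ occurs in only finitely many harmonics $\cos i\vartheta.$ Let $m\ge j$ be the largest $i$ for which its algebraic multiplicity is odd. Its multiplicities in the harmonics $2m,3m,\dots$ are even, so its multiplicity in $\E_m$ is odd. $\hfill\Box$

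\smallskip
{\it Proof of Theorem~2.} Take $q=q_\alpha+W$ from the proof of Theorem~1, with $h,$ $b,$ $p,$ $m$ from Proposition~1 and $\|W\|_X$ small. The quadratic form of $-\Delta+q_\alpha$ is $\int\psi^2|\nabla(\psi^{-1}y)|^2.$ So Hardy's inequality and the smallness of $W$ give $-\Delta+q\ge c|x|^{-2}.$

It remains to prove smoothness. Put $Y=\partial_\vartheta W.$ By (\ref{equiv}), $\Phi'(q)Y=\partial_\vartheta\Phi(q)=0.$ By (\ref{multi}), estimate (\ref{fred}) holds for $\Phi'(q),$ uniformly for small $W.$ Since $W$ has zero mean in $\vartheta,$
\begin{equation}\label{poinc}
\|c(|D|)W\|_\HH\le\|c(|D|)Y\|_\HH
\end{equation}
for every radial multiplier $c.$

Suppose that the derivatives of $Y$ up to order $l$ lie in $\HH,$ as they do for $l=n-1.$ By (\ref{poinc}), so do those of $W.$ By interpolation, the derivatives of $q$ and $Y$ up to order $(l+1)/2$ are $O(\la x\ra^{-4}).$ Apply to $\Phi'(q)Y=0$ a derivative $\partial^\beta$ of order $l,$ and then the difference quotient $d_y$ with a small step $y\in\R^3.$ Only two terms contain a factor of order $l+1,$ namely those in which all the operations fall on $Y$ or all fall on one copy of $q.$ So (\ref{multi}) and (\ref{fred}) give
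$$
\|d_y\partial^\beta Y\|_\HH\le C\|\la x\ra^4Y\|_\infty\|d_y\partial^\beta W\|_\HH+C_l,
$$
with $C$ independent of $l.$ Sum the squares over all ordered $l$-tuples of derivatives, and average over the directions of $y.$ The resulting multiplier is radial. By (\ref{poinc}) and the smallness of $Y,$ the first term on the right can be absorbed. Hence the derivatives of $Y$ of order $l+1$ lie in $\HH.$

By induction, $W$ belongs to every Sobolev space. Interpolation with $\la x\ra^sW\in L^2$ gives $|\partial^\beta W|\le C_\beta\la x\ra^{-N}$ for all $\beta.$ The family (\ref{family}) therefore has all the stated properties. $\hfill\Box$

\end{document}
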